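\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hi}{\operatorname{Hilb}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
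\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ra}{\longrightarrow}

\begin{document}

\title[A syzygy theorem for coherent sheaves]{A syzygy theorem for
coherent sheaves, and determinantal schemes of large depth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a finitely generated graded module over
$\CC[x_0,\dots,x_N]$. Let $r$ be the largest total Betti number of a
stalk of the sheaf $\tilde M$ on $\PP^N$, and let $z\le r^2/4$ be the
codimension of the locus where this maximum is attained.

We study three problems: (1) to bound the projective dimension of $M$
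in terms of $r$, (2) to decide when $M$ has the Betti numbers of one of
its stalks, and (3) to decide when a scheme with determinantal
singularities is determinantal. Assume $\depth M>r+z$. For (1) we prove
that at most $r$ different degrees occur in the minimal free resolution
of $M$, so that $\pd M<r$. The depth bound in the statement on degrees
is sharp. For (2) we prove that $M$ has the Betti numbers of a stalk if
in addition $N\ge (r-1)(r+2)^2/4$, and that the vanishing of any
$r+z-1$ consecutive intermediate cohomology modules can replace the
depth hypothesis. This carries the Evans--Griffith theorem from vector
bundles to arbitrary coherent sheaves. For (3) we deduce that, under the
same hypotheses, a scheme with generic determinantal singularities is
standard determinantal and unobstructed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper compares the minimal free resolution of a graded module with
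the minimal free resolutions of the stalks of its sheaf. Localization
can only decrease Betti numbers, and it usually does: the vertex of a
cone is usually more singular than its other points. Two classical
theorems say that this cannot happen when the depth is large. The first
is the bound of J.A. Eagon and D.G. Northcott \cite{EN} for the height
of a determinantal ideal. It settles the case of modules of projective
dimension one, whatever their singularities. The second is the syzygy
theorem of E.G. Evans and P. Griffith \cite{EG} (see also \cite{Ein}),
which says in its geometric form that a vector bundle $\cE$ of rank $r$
on $\PP^N$ splits if $H^i_*(\cE)=0$ for $1\le i\le r-1$. Here the
projective dimension is arbitrary, but singularities are not allowed.

Many results lie between these two. D. Eisenbud, C. Huneke and B. Ulrich
\cite{EHU} bounded the heights of Fitting ideals in terms of data at the
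closed point, such as the size of a presentation or the analytic spread.
N. Mohan Kumar, C. Peterson and A.P. Rao \cite{KPR} proved a splitting
criterion for bundles with $H^i_*(\cE)=0$ for all $1<i<N-1$. For ideals
of smooth varieties, the equality of local and global Betti numbers is
the subject of R. Hartshorne's conjecture on complete intersections
\cite{Ha}. It is known when the number of equations (G. Faltings
\cite{Fa}) or the degree (see \cite{ESS}, \cite{Fe} and their
references) is small with respect to the dimension. We know of no
published statement which allows arbitrary singularities and, like the
syzygy theorem, asks nothing of the module beyond a lower bound for its
depth.

\vskip 2mm
Our interest comes from the theory of determinantal schemes.
G. Ellingsrud \cite{El} proved that arithmetically Cohen--Macaulay (ACM)
schemes of codimension 2 are unobstructed. His proof has two halves:
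these schemes are determinantal by the Hilbert--Burch theorem, and
their deformations come from deforming the matrix. J.O. Kleppe and
R.M. Mir\'o-Roig \cite{KM} extended the second half to higher
codimension under numerical assumptions, and their conjectures were
later proved in wide ranges by D. Faenzi and M.L. Fania \cite{FF} and by
Kleppe \cite{Kl}; see \cite{KM2} for minors of any size. The first half
fails in codimension $\ge 3$, and one would like a criterion for a
locally determinantal scheme to be given by one global matrix. Such a
criterion must, to begin with, force the global Betti numbers to be the
expected ones.

\vskip 2mm
We prove a syzygy theorem for all coherent sheaves. Let $M$ be a graded
module over $\CC[x_0,\dots,x_N]$. Let $r$ be the maximum of the total
Betti numbers of the stalks of $\tilde M$, let $Z\subset\PP^N$ be the
locus where it is attained, and let $z$ be the codimension of $Z$. One
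always has $z\le r^2/4$. Our hypothesis is
\begin{equation}\label{hyp}
\depth M>r+z .
\end{equation}
For a vector bundle, $r$ is the rank, $z=0$, and (\ref{hyp}) is the
hypothesis of Evans and Griffith. The cokernel of a generic matrix,
which is extremal for the Eagon--Northcott bound, has depth exactly
$r+z$ (Example \ref{sharp}). We show that (\ref{hyp}) implies that {\em
at most $r$ different degrees occur in the minimal free resolution of
$M$}, and hence that $\pd M<r$ (Corollary \ref{pdgap}). If moreover
$N\ge(r-1)(r+2)^2/4$, then {\em $M$ has the same Betti numbers as its
stalk at every point of $Z$} (Theorem \ref{MAIN}). No bound is imposed
on the degrees, the number of generators or the projective dimension.
We have not been able to remove the condition on $N$, which the two
classical theorems do not need, and our proofs use both the grading and
characteristic zero.

\vskip 2mm
The paper is organized as follows. Section 2 collects the definitions
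and the known results that we use. In section 3 we bound the number of
degrees occurring in a minimal complex whose homology has constant rank
along a subvariety (Theorem \ref{degrees}). The point is that the top
Chern class of a vector bundle annihilates its Dolbeault cohomology, and
this makes every such degree a root of one polynomial of degree $r$. In
section 4 we use this bound to apply a Schur functor without making the
complex too long, and we obtain the main theorem. We also show that any
$r+z-1$ consecutive vanishing intermediate cohomology modules can take
the place of (\ref{hyp}) (Theorem \ref{gap}). In particular, a locally
Cohen--Macaulay scheme whose depth is large with respect to its
codimension and to the multiplicities of its points is ACM (Corollary
\ref{mult}). In section 5 we pass from Betti numbers to equations. If
the worst singularities of $X$ are modelled on a rigid cone, then $I(X)$
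is obtained by substituting a regular sequence in the equations of the
cone (Theorem \ref{model}). For schemes with generic determinantal
singularities this gives both halves of Ellingsrud's theorem, in any
codimension (Corollary \ref{det}). Section 6 states a conjecture
suggested by these results.

\vskip 4mm
{\bf Notation:} We work over $\CC$, and points are closed points. We put
$R=\CC[x_0,\dots,x_N]$. The letter $A$ denotes a standard graded
$\CC$-algebra, and $\fm$ is the irrelevant ideal of $R$ or $A$. For a
coherent sheaf $\cF$ on $\PP^N$ we write
$H^i_*(\cF)=\bigoplus_jH^i(\cF(j))$. A closed subscheme $X\subset\PP^N$
has ideal sheaf $\cI_X$ and saturated ideal $I(X)$. We set
$$q(r):=\lfloor (r+2)^2/4\rfloor=\lfloor r^2/4\rfloor+r+1 .$$

\section{Preliminaries}

In this section we fix the terminology on complexes and Betti numbers,
and we recall the Euler complex and two theorems needed later.

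\vskip 2mm
A {\em free complex} over $A$ is a bounded complex $(F,d)$ of finitely
generated graded free $A$-modules with differentials of degree 0. It is
{\em minimal} if $dF\subset\fm F$, and it has {\em length} $\le p$ if
its non-zero terms lie in $p+1$ consecutive homological degrees. An
integer $j$ is a {\em degree of $F$} if $A(-j)$ is a summand of some
$F_i$. For $x\in\Proj A$ we write $F|_x=\tilde F\otimes k(x)$, and
$H(F|_x)$ for its total homology.

\begin{definition}
For a finitely generated graded $R$-module $M$, a coherent sheaf $\cF$
on $\PP^N$ and a point $x$, we put
$$\beta_i(M)=\dim\Tor_i^R(M,\CC),\qquad
\beta_i(\cF,x)=\dim\Tor_i^{\cO_{\PP^N,x}}(\cF_x,k(x)).$$
We denote by $r(\cF)$ the maximum of $\sum_i\beta_i(\cF,x)$ over
$x\in\PP^N$, by $Z(\cF)$ the set of points where it is attained, and we
put $z(\cF)=N-\dim Z(\cF)$.
\end{definition}

If $F$ is a free complex over $R$ and $\tilde F$ is quasi-isomorphic to
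$\cF$, then
\begin{equation}\label{semi}
\beta_i(\cF,x)=\dim H_i(F|_x)\le\rk F_i .
\end{equation}
Hence $r(\cF)$ is finite, and $Z(\cF)$ is closed by semicontinuity.

\begin{lemma}\label{codim}
Let $r=r(\cF)$ and $z=z(\cF)$. Then $z\le\lfloor r^2/4\rfloor$, i.e.
$r+z<q(r)$.
\end{lemma}

\begin{proof}
Take $x\in Z(\cF)$ and extend the minimal free resolution of $\cF_x$ to
a neighbourhood of $x$. There $Z(\cF)$ is the zero set of the entries of
the differentials. Their number is
$\sum_i\beta_i(\cF,x)\beta_{i+1}(\cF,x)$, which is at most the product
of the sum of the even and the sum of the odd Betti numbers, hence at
most $r^2/4$. We conclude by Krull's theorem.
\end{proof}

Let $K_i=\Omega^i_{A/\CC}$, graded so that the exterior derivative
$d_{\rm dR}$ has degree 0, and let $\iota:K_i\to K_{i-1}$ be the
contraction with the Euler derivation. It is $A$-linear, and
$d_{\rm dR}\iota+\iota d_{\rm dR}$ is multiplication by $j$ on forms of
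degree $j$. Therefore the {\em Euler complex}
\begin{equation}\label{euler}
\cdots\ra K_2\ra K_1\ra K_0=A\ra\CC\ra0
\end{equation}
is exact. For $A=R$ it is the Koszul complex. We write $K_{\le a}$ for
the subcomplex $K_a\to\cdots\to K_0$ of $K$.

Let $W$ be a smooth projective variety with a morphism $W\to\Proj A$,
and let $\cL$ be the pull-back of $\cO(1)$. We write $F_W$ for the
pull-back of $\tilde F$. For a bounded complex $\cG$ of coherent sheaves
on $W$ we put
$$\HH(\cG)=\bigoplus_{a,i}H^i(W,\cG\otimes\Omega^a_W).$$
This is a module over the Hodge ring $\HH(\cO_W)=H^*(W,\CC)$, and exact
triangles give long exact sequences of modules. We put
$h=c_1(\cL)\in H^1(W,\Omega^1_W)$.

The $\CC^*$-bundle $\Spec_W\bigoplus_{j\in\ZZ}\cL^j$ maps equivariantly
to $\Spec A$. Let $\cK_i$ be the vector bundle on $W$ of invariant
$i$-forms on this $\CC^*$-bundle. An element of $K_i$ of degree $j$
pulls back to a section of $\cK_i\otimes\cL^j$. Contraction with the
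Euler field makes $\cK$ an exact complex, whose sheaf of $i$-cycles is
$\Omega^i_W$. So the inclusion
\begin{equation}\label{qis}
\Omega^a_W[a]\ra\cK_{\le a}
\end{equation}
is a quasi-isomorphism.

\begin{lemma}\label{unit}
The class in $H^a(W,\Omega^a_W)$ of the inclusion
$\cO_W=\cK_0\to\cK_{\le a}$ is a non-zero multiple of $h^a$.
\end{lemma}

\begin{proof}
For $a=1$ it is, up to sign, the class of the Atiyah extension
$0\to\Omega^1_W\to\cK_1\to\cO_W\to0$ of $\cL$, which is a non-zero
multiple of $h$ \cite{At}. Since contraction is a derivation, the wedge
product $\cK_{\le a}\otimes\cK_{\le b}\to\cK_{\le a+b}$ is a map of
complexes. It is compatible with (\ref{qis}) and sends $1\otimes1$ to
$1$. The general case follows.
\end{proof}

Let $\lambda$ be a partition of $m$. For a complex $F$, the symmetric
group acts on $F^{\otimes m}$ with the usual sign rule. The {\em Schur
complex} $S_\lambda F$ is the image of a Young idempotent of shape
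$\lambda$ (cf. \cite{ABW}). It is a direct summand of $F^{\otimes m}$,
and its formation commutes with base change. Over a field we have
$H(S_\lambda F)=S_\lambda H(F)$, by the K\"unneth formula.

\begin{theorem}[\cite{BR}; \cite{De}, Corollaire 1.9]\label{hook}
Let $\lambda$ be the rectangle with $a+1$ rows and $b+1$ columns, and
let $V$ be a finite dimensional $\ZZ$-graded vector space. Then
$S_\lambda V=0$ if and only if $\dim V_{\rm even}\le a$ and
$\dim V_{\rm odd}\le b$.
\end{theorem}

The next result is used only in section 5.

\begin{theorem}[Faltings \cite{Fa}]\label{faltings}
A smooth connected subvariety of $\PP^N$ which is the scheme-theoretic
intersection of at most $N/2$ hypersurfaces is a complete intersection.
\end{theorem}

\section{Upper bound for the number of degrees}

Our aim in this section is to bound the number of different degrees of a
minimal free complex in terms of the rank of its homology along a
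subvariety. We work over an arbitrary standard graded algebra $A$, and
$W\to\Proj A$ is as in section 2. The use of differential forms to study
free complexes goes back to \cite{AL}. We begin with the
Cayley--Hamilton identity for the curvature of a bundle.

\begin{lemma}\label{top}
Let $\cE$ be a vector bundle of rank $\rho$ on $W$. Then $c_\rho(\cE)$
annihilates $\HH(\cE)$.
\end{lemma}

\begin{proof}
We may assume $\rho\ge1$, and we compute $\HH(\cE)$ with the Dolbeault
complex. Let $\nabla'+\bar\partial$ be the Chern connection of a
Hermitian metric on $\cE$. Its curvature
$\Theta=\bar\partial\nabla'+\nabla'\bar\partial$ is a
$\bar\partial$-closed $(1,1)$-form with values in $\End\cE$. In a
holomorphic frame, $\Theta$ is a matrix of $\bar\partial$-closed forms
which commute with each other. Hence its adjugate matrix
$\Theta^\sharp$ is a globally defined, $\bar\partial$-closed
$(\rho-1,\rho-1)$-form with values in $\End\cE$, and
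$\Theta^\sharp\wedge\Theta=\det\Theta\cdot{\rm id}$. For every
$\bar\partial$-closed $\cE$-valued form $\alpha$ we get
$$\det\Theta\wedge\alpha=\Theta^\sharp\wedge\bar\partial\nabla'\alpha
=\bar\partial(\Theta^\sharp\wedge\nabla'\alpha).$$
Since $\det\Theta$ represents a non-zero multiple of $c_\rho(\cE)$, the
lemma follows.
\end{proof}

On the other hand, a minimal generator of a complex produces a class
with small annihilator.

\begin{proposition}\label{key}
Let $F$ be a minimal free complex over $A$ of length $\le p$, and let
$j$ be a degree of $F$. If $\gamma\in\HH(\cO_W)$ annihilates
$\HH(F_W\otimes\cL^j)$, then $h^p\gamma=0$.
\end{proposition}

\begin{proof}
After twisting and shifting $F$, we may assume that $j=0$, that a
homogeneous basis of $F_0$ contains an element $u$ of degree 0, and that
$F_i=0$ unless $-a\le i\le b$, where $a,b\ge0$ and $a+b=p$.

As $F$ is minimal, the coefficient of $u$ modulo $\fm$ is a map of
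complexes $F\to\CC$. Likewise, evaluation at $u$ modulo $\fm$ is a map
of complexes $F^*=\Hom_A(F,A)\to\CC$. By the exactness of (\ref{euler})
they lift to homogeneous maps of complexes to $K$. Because of the range
in which $F$ lives, these are maps
$$\varphi:F\ra K_{\le b},\qquad \psi:F^*\ra K_{\le a}.$$
We regard $\psi$ as a cycle of $F\otimes_AK_{\le a}$ of homological and
internal degree 0. Its image under
\begin{equation}\label{pair}
F\otimes K_{\le a}\stackrel{\varphi\otimes1}{\ra}
K_{\le b}\otimes K_{\le a}\stackrel{\wedge}{\ra}K_{\le p}
\end{equation}
is an element of $K_0=A$ of degree 0, that is, a constant. Only the
component of $\psi$ in $F_0\otimes K_0=F_0$ contributes to it, and this
component is $u$ modulo $\fm F_0$. So the constant is 1.

Now we pull back to $W$ and use (\ref{qis}). The cycle $\psi$ gives a
class
$$e\in H^0(W,F_W\otimes\cK_{\le a})=H^a(W,F_W\otimes\Omega^a_W)
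\subset\HH(F_W).$$
The map $\varphi$ gives a morphism $F_W\to\Omega^b_W[b]$ in the derived
category. Together with the wedge product it induces an
$\HH(\cO_W)$-linear map $\Phi:\HH(F_W)\to\HH(\cO_W)$. By (\ref{pair})
and Lemma \ref{unit}, $\Phi(e)$ is a non-zero multiple of $h^p$. Finally
$\Phi(e)\gamma=\Phi(e\gamma)=0$.
\end{proof}

Combining the two statements we obtain the main result of this section.

\begin{theorem}\label{degrees}
Let $F$ be a minimal free complex over $A$ of length $\le p$. Let
$Z\subset\Proj A$ be an irreducible closed subset such that
$\dim H(F|_x)=r$ for all $x\in Z$. If
$$\dim Z\ge p+r,$$
then $F$ has at most $r$ different degrees.
\end{theorem}

\begin{proof}
Let $W\to Z$ be a resolution of singularities and put $n=\dim W$. The
ranks of the differentials of $F_W$ are lower semicontinuous functions
on $W$. Their sum is constant, so each of them is constant. Hence the
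homology sheaves $\cH_i$ of $F_W$ are vector bundles, and their ranks
$\rho_i$ add up to $r$. For $j\in\ZZ$ we put
$$\gamma_j=\prod_ic_{\rho_i}(\cH_i\otimes\cL^j)
=\prod_i\Big(\sum_{l=0}^{\rho_i}c_l(\cH_i)(jh)^{\rho_i-l}\Big).$$
The canonical truncations filter $F_W\otimes\cL^j$ with quotients
$(\cH_i\otimes\cL^j)[i]$. By Lemma \ref{top} and the long exact
sequences, $\gamma_j$ annihilates $\HH(F_W\otimes\cL^j)$.

The function
$$P(j)=\int_Wh^{n-r}\gamma_j$$
is a polynomial in $j$ of degree exactly $r$, with leading coefficient
$\int_Wh^n=\deg Z$. If $j$ is a degree of $F$, then $h^p\gamma_j=0$ by
Proposition \ref{key}. Since $n-r\ge p$, we get $P(j)=0$. So all degrees
of $F$ are roots of $P$.
\end{proof}

\begin{remark}
For $r=0$ the theorem says that a non-zero minimal complex which is
exact along $Z$ has length greater than $\dim Z$. This is the graded
new intersection theorem of C. Peskine and L. Szpiro \cite{PS}.
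\end{remark}

\begin{corollary}\label{pdgap}
Let $M\ne0$ be a finitely generated graded $R$-module, $r=r(\tilde M)$
and $z=z(\tilde M)$. If $\depth M>r+z$, then the minimal free resolution
of $M$ has at most $r$ different degrees, and $\pd M<r$. In particular,
for every $M\neq0$,
$$\pd M<r\qquad\mbox{or}\qquad\depth M<q(r).$$
\end{corollary}

\begin{proof}
The minimal free resolution $F$ has length $p=N+1-\depth M\le N-z-r$. So
Theorem \ref{degrees} applies to a component of $Z(\tilde M)$ of
dimension $N-z$. The least degree of a generator of $F_i$ increases
strictly with $i$, whence $p+1\le r$. The last assertion follows from
Lemma \ref{codim}.
\end{proof}

\begin{example}\label{sharp}
The bound on the number of degrees fails for $\depth M=r+z$. Take
$0\le a\le b$ with $b\ge1$, and let $R$ be the polynomial ring in the
$N+1=(a+1)(b+1)$ variables $y_{ij}$, $0\le i\le b$, $0\le j\le a$.
Choose integers $u_0<\dots<u_b<v_0<\dots<v_a$, and define $M$ by
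$$0\ra\bigoplus_jR(-v_j)\ra\bigoplus_iR(-u_i)\ra M\ra0,$$
where the matrix has entries $y_{ij}^{v_j-u_i}$. At a point where the
matrix has rank $\rho\ge1$, the total Betti number is $a+b+2-2\rho$. So
$r=a+b$, and $Z(\tilde M)$ is the rank one locus, of codimension $z=ab$.
We have $\depth M=N=r+z$, and the resolution has $r+2$ different
degrees. For $a=0$ the sheaf $\tilde M$ is a vector bundle. For $b=a+1$
it is a twisted ideal sheaf of a determinantal scheme of codimension 2.
\end{example}

\section{The Betti numbers of a module of large depth}

In this section we turn the bound for the number of degrees into a bound
for the ranks. The idea is to apply a Schur functor which kills all the
fibres of the complex. Exterior powers of free resolutions were used in
a similar way by K. Lebelt \cite{Le}. Such a functor multiplies the
length of a complex, so it cannot be applied directly to a resolution
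whose length may be close to $N$. Theorem \ref{degrees} removes this
difficulty.

\vskip 2mm
The following lemma is a graded form of the class inequality of
\cite{ABI}. It has a short proof in our setting.

\begin{lemma}\label{class}
Let $G\ne0$ be a minimal free complex over $A$. Assume that there are
decompositions $G_i=G_i^0\oplus\dots\oplus G_i^L$ into graded free
modules with $dG^w_i\subset\bigoplus_{w'<w}G^{w'}_{i-1}$. If $G|_x$ is
exact for all $x\in\Proj A$, then $L>\dim\Proj A$.
\end{lemma}

\begin{proof}
Choose homogeneous bases of the modules $G^w_i$, and let $u$ be a basis
element with $w$ as small as possible. Then $du=0$. After twisting and
shifting, $u\in G_0$ has degree 0.

We construct a homogeneous map of complexes $\varphi:G\to K$ with
$\varphi(u)=1$ and $\varphi(G^w_i)=0$ for $i>w$. It is zero on $G_i$ for
$i<0$ and on the basis elements of $G_0$ other than $u$. For $i\ge1$ we
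use induction on $w$. If $v$ is a basis element of $G^w_i$, then
$\varphi(dv)$ is already defined. It is a cycle if $i\ge2$, and it lies
in $\fm$ if $i=1$. When $i\le w$, we use (\ref{euler}) to choose a
homogeneous $\varphi(v)$ with $\iota\varphi(v)=\varphi(dv)$. When $i>w$,
we have $\varphi(dv)=0$ by induction, and we put $\varphi(v)=0$.

Thus $\varphi$ has values in $K_{\le L}$. Let $W$ be a resolution of
singularities of a reduced component of $\Proj A$ of maximal dimension.
The inclusion $\cO_W\to\cK_{\le L}$ factors as
$\cO_W\stackrel{u}{\to}G_W\stackrel{\varphi}{\to}\cK_{\le L}$, and $G_W$
is exact because all its fibres are. Lemma \ref{unit} gives $h^L=0$, so
$L>\dim W$.
\end{proof}

\begin{proposition}\label{ranks}
Let $F$ be a minimal free complex over $A$ with at most $s\geq 1$
different degrees. Assume that $\dim H_{\rm even}(F|_x)\le a$ and
$\dim H_{\rm odd}(F|_x)\le b$ for all $x\in\Proj A$. If
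$$\dim\Proj A\ge(s-1)(a+1)(b+1),$$
then $\rk F_{\rm even}\le a$ and $\rk F_{\rm odd}\le b$.
\end{proposition}

\begin{proof}
Let $j_0<j_1<\cdots$ be the degrees of $F$. Choose a homogeneous basis,
and give weight $w$ to the basis elements of degree $j_w$. The weights
lie between $0$ and $s-1$, and the differential lowers them strictly
because $F$ is minimal.

Let $\lambda$ be the rectangle of Theorem \ref{hook}, and put
$m=(a+1)(b+1)$ and $G=S_\lambda F$. The total weight decomposes
$F^{\otimes m}$ into graded free summands, which are stable under the
symmetric group. So the minimal complex $G$ has a decomposition as in
Lemma \ref{class}, with $L=(s-1)m\le\dim\Proj A$. For every $x$ we have
$H(G|_x)=S_\lambda H(F|_x)=0$ by Theorem \ref{hook}. Therefore $G=0$.
Then $S_\lambda(F/\fm F)=0$, and we apply Theorem \ref{hook} once more.
\end{proof}

\begin{proposition}\label{complex}
Let $\cF\ne0$ be a coherent sheaf on $\PP^N$, $r=r(\cF)$, $z=z(\cF)$,
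and assume $N\ge(r-1)q(r)$. Let $F$ be a minimal free complex over $R$
of length $\le N-r-z$ such that $\tilde F$ is quasi-isomorphic to $\cF$.
Then $\rk F_i=\beta_i(\cF,x)$ for all $i\in\ZZ$ and all $x\in Z(\cF)$.
\end{proposition}

\begin{proof}
By Theorem \ref{degrees}, $F$ has at most $r$ different degrees. Fix
$x\in Z(\cF)$, and let $a$ and $b$ be the sums of the even and of the
odd Betti numbers at $x$. At any other point the corresponding sums
$a'$, $b'$ satisfy $a'-b'=\rk\cF=a-b$ and $a'+b'\le r=a+b$. Hence
$a'\le a$ and $b'\le b$. Since $(a+1)(b+1)\le q(r)$, Proposition
\ref{ranks} gives $\sum_i\rk F_i\le r$. So all the inequalities
(\ref{semi}) at $x$ are equalities.
\end{proof}

We can now prove the main theorem of the paper.

\begin{theorem}\label{MAIN}
Let $M\ne0$ be a finitely generated graded $R$-module, $r=r(\tilde M)$
and $z=z(\tilde M)$. Assume
$$\depth M>r+z\qquad\mbox{and}\qquad N\ge(r-1)q(r).$$
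Then $\beta_i(M)=\beta_i(\tilde M,x)$ for all $i$ and all
$x\in Z(\tilde M)$. Both assumptions hold if $\tilde M\ne0$ and
$\depth M\ge r(r+2)^2/4$.
\end{theorem}

\begin{proof}
The depth is positive, so $\tilde M\ne0$. The minimal free resolution of
$M$ has length $N+1-\depth M\le N-r-z$, and Proposition \ref{complex}
applies. The last assertion follows from Lemma \ref{codim} and the
inequality $N\ge\depth M-1$.
\end{proof}

For $M=H^0_*(\cF)$, the depth hypothesis says that $H^i_*(\cF)=0$ for
$1\le i\le r+z-1$. Since Proposition \ref{complex} holds for complexes,
the position of this interval turns out to be irrelevant.

\begin{definition}
Let $\cF\ne0$ be a coherent sheaf on $\PP^N$, $r=r(\cF)$ and $z=z(\cF)$.
We say that $\cF$ has a {\em long gap} if there is an integer $\nu$,
$0\le\nu\le N-r-z$, such that $H^i_*(\cF)=0$ for $\nu<i<\nu+r+z$.
\end{definition}

\begin{theorem}\label{gap}
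Assume that $\cF$ has a long gap and that $N\ge(r-1)q(r)$, where
$r=r(\cF)$. Then $M=H^0_*(\cF)$ is finitely generated, and
$\beta_i(M)=\beta_i(\cF,x)$ for all $i$ and all $x\in Z(\cF)$. In
particular $H^i_*(\cF)=0$ for $1\le i\le N-r$.
\end{theorem}

\begin{proof}
Every non-zero stalk of $\cF$ has projective dimension $<r$, hence depth
$>N-r\ge\nu$. By Serre's theorem \cite{Se}, $H^i(\cF(j))=0$ for
$i\le\nu$ and $j\ll0$. So $M$ is finitely generated, and $H^i_*(\cF)$
has finite length for $1\le i\le\nu$.

Let $C$ be the \v Cech complex of graded $R$-modules which computes the
modules $H^i_*(\cF)$. Its canonical truncation $\tau^{\le\nu}C$ has
finitely generated cohomology, so it is quasi-isomorphic to a minimal
free complex $F$. By the previous paragraph, $\tilde F$ is
quasi-isomorphic to $\cF$. By minimality and Nakayama's lemma, $F_i=0$
for $i<-\nu$.

The complex $C$ has no local cohomology at $\fm$. The cohomology of
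$\tau^{>\nu}C$ is $\fm$-torsion and lies in degrees $\ge\nu+r+z$. Hence
$H^i_\fm(F)=0$ for $i\le\nu+r+z$. Let $l$ be the largest integer with
$F_l\ne0$. By minimality,
$$H^{N+1-l}_\fm(F)=H_l(F\otimes H^{N+1}_\fm(R))$$
contains the socle of $F_l\otimes H^{N+1}_\fm(R)$, which is not zero. It
follows that $l\le N-\nu-r-z$, so $F$ has length $\le N-r-z$.

Now Proposition \ref{complex} gives $\rk F_i=\beta_i(\cF,x)$. In
particular $F_i=0$ for $i<0$, so $F$ is the minimal free resolution of
$M$. The last assertion holds because $\pd M<r$.
\end{proof}

For subschemes, $r$ is controlled by multiplicities, and we get a
criterion in which the degree plays no role.

\begin{corollary}\label{mult}
Let $X\subset\PP^N$ be a locally Cohen--Macaulay subscheme of pure
codimension $c\ge2$, all of whose points have multiplicity $\le e$. Put
$r_0=2^ce-1$. Assume that $N\ge(r_0-1)q(r_0)$, and that
$H^i_*(\cI_X)=0$ for $q(r_0)-2$ consecutive values of $i$ between $1$
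and $N-1$. Then $I(X)$ has the Betti numbers of $\cI_{X,x}$ for some
$x\in X$. In particular:
\begin{itemize}
\item[(i)] $X$ is ACM, and $I(X)$ has at most $r_0$ generators;
\item[(ii)] if $X$ is locally Gorenstein, it is arithmetically
Gorenstein;
\item[(iii)] if $X$ is a local complete intersection, it is a complete
intersection.
\end{itemize}
\end{corollary}

\begin{proof}
Let $x\in X$. The quotient of $\cO_{X,x}$ by $N-c$ general members of a
regular system of parameters of $\cO_{\PP^N,x}$ has length $\le e$. The
Betti numbers of $\cO_{X,x}$ are the dimensions of the Koszul homology
of this quotient with respect to the other $c$ parameters, so their sum
is at most $2^ce$. Hence $r(\cI_X)\le r_0$, and $\cI_X$ has a long gap
by Lemma \ref{codim}. Since $c\ge2$ we have $Z(\cI_X)\subset X$, and we
apply Theorem \ref{gap}.
\end{proof}

\section{Unobstructedness of schemes with determinantal singularities}

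We now consider the problem of recovering the equations of a scheme, and
not only its Betti numbers, from its worst singularities. We keep the
notation of the previous sections, and we put
$S=\CC[y_1,\dots,y_\kappa]$.

\begin{definition}\label{rigid}
A homogeneous ideal $J\subset S$ is a {\em rigid model} if
\begin{itemize}
\item[(a)] $J$ is minimally generated by forms of a single degree $t$,
which have a non-zero linear syzygy;
\item[(b)] the stabilizer $\Gamma\subset\GL(S_1)$ of $J$ acts
irreducibly on $S_1$;
\item[(c)] $S/J$ is rigid, i.e. every $S$-linear map $J\to S/J$ is
induced by a derivation of $S$.
\end{itemize}
A subscheme $X\subset\PP^N$ {\em has the singularity $J$} at $x$ if
$\cI_X\hat\cO_{\PP^N,x}=J\hat\cO_{\PP^N,x}$ for some choice of
$y_1,\dots,y_\kappa$ as part of a regular system of parameters of
$\hat\cO_{\PP^N,x}$.
\end{definition}

\begin{example}\label{minors}
The ideal of $t\times t$ minors of a generic $m\times n$ matrix,
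$1\le t\le m\le n$, is a rigid model unless $t=m=n$. A linear syzygy
comes from a determinant with a repeated row, $\GL_m\times\GL_n$ acts
irreducibly on the entries, and (c) is \cite{BV}, Theorem 15.10.
\end{example}

Until the end of the proof of Theorem \ref{model} we fix a rigid model
$J$ and a subscheme $X\subset\PP^N$. We put $I=I(X)$, $r=r(\cI_X)$,
$Z=Z(\cI_X)$, and we assume:

\vskip 2mm
\noindent $(*)$\quad {\em $\cI_X$ has a long gap, $N\ge(r-1)q(r)$, and
$X$ has the singularity $J$ at every point of $Z$.}

\begin{lemma}\label{Zci}
$Z$ is a smooth complete intersection of codimension $\kappa<N/2$.
\end{lemma}

\begin{proof}
Let $\fa$ be the ideal generated by the entries of the differentials in
the minimal free resolution $F$ of $I$. By Theorem \ref{gap}, $F$ has
total rank $r$. So the zero set of $\fa$ is $Z$, the resolution $F$
remains minimal at each $x\in Z$, and $\fa$ has at most $r^2/4$
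generators.

The entries of the minimal free resolution of $J$ generate a
$\Gamma$-stable ideal which contains a non-zero linear form. By (b), it
is $(y_1,\dots,y_\kappa)$. The uniqueness of minimal resolutions gives
$\fa\hat\cO_{\PP^N,x}=(y_1,\dots,y_\kappa)$ for $x\in Z$. Hence $\fa$
defines a smooth scheme of pure codimension $\kappa\le r^2/4$. By (a) we
have $r\ge3$, so $r^2/4<q(r)\le N/2$. Thus any two components of $Z$
meet, $Z$ is connected, and Theorem \ref{faltings} applies.
\end{proof}

We put $\fb=I(Z)$ and $B=R/\fb$. This is a normal graded domain of
dimension $\ge2$. A choice of homogeneous generators
$g_1,\dots,g_\kappa$ of $\fb$, of degrees $d_1,\dots,d_\kappa$,
identifies $\bigoplus_n\fb^n/\fb^{n+1}$ with $B\otimes S$, the class of
$g_a$ being $y_a$. This ring has a second grading, coming from $R$, in
which $y_a$ has degree $d_a$. We call it the {\em weight}. The powers of
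$\fb$ are $\fb$-primary, so $(*)$ implies $I\subset\fb^t$.

\begin{lemma}\label{initial}
There are homogeneous generators $g_1,\dots,g_\kappa$ of $\fb$,
homogeneous minimal generators $f_1,\dots,f_\mu$ of $I$, and an ideal
$J'$ in the $\GL(S_1)$-orbit of $J$, such that $J'_t$ has a basis
$p_1,\dots,p_\mu$ which is homogeneous for the weight and satisfies
$$f_i\equiv p_i(g_1,\dots,g_\kappa)\pmod{\fb^{t+1}}.$$
Moreover, the class of any form $f\in I\cap\fb^n$ in
$\fb^n/\fb^{n+1}$ lies in $B\otimes J'_n$.
\end{lemma}

\begin{proof}
We start with any $g_a$ and any minimal generators $f_i$, and we denote
by $f_i^*\in B\otimes S_t$ their classes. Put $V=\Spec B$. By Theorem
\ref{gap} the $f_i$ generate $\cI_{X,x}$ minimally for $x\in Z$. So, by
$(*)$, for $v\in V\setminus\{0\}$ the forms $f^*_i(v)\in S_t$ are a basis
of a subspace $\theta(v)$ in the orbit $O\cong\GL(S_1)/\Gamma$ of $J_t$
in the Grassmannian. The group $\Gamma$ has a faithful irreducible
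representation, so it is reductive and $O$ is affine. As $V$ is normal
of dimension $\ge2$, $\theta$ extends to a morphism $\theta:V\to O$.

For $\tau\in\CC^*$, let $\delta_\tau$ be the automorphism
$y_a\mapsto\tau^{d_a}y_a$ of $S$. The $f_i^*$ are homogeneous for the
weight, whence $\theta(\tau v)=\delta_\tau^{-1}\theta(v)$. In particular
$\theta(0)$ has a basis $p_1,\dots,p_\mu$ which is homogeneous for the
weight. Let $J'$ be the ideal that it generates.

The map $\GL(S_1)\to O$, $\sigma\mapsto\sigma J'_t$, is smooth, and it
is $\CC^*$-equivariant for the action
$\sigma\mapsto\delta_\tau^{-1}\sigma\delta_\tau$. So
$\CC[O]\to\CC[\GL(S_1)]$ is a smooth homomorphism of graded rings, $B$
is a graded $\CC[O]$-algebra through $\theta$, and the identity matrix
defines a graded $\CC[O]$-homomorphism $\CC[\GL(S_1)]\to B/B_{\ge1}$. By
smoothness, a graded $\CC[O]$-homomorphism to $B/B_{\ge n}$ lifts to
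$B/B_{\ge n+1}$. The degree preserving component of a lifting is again a
lifting, because the kernel has square zero. In the limit we obtain a
graded homomorphism to $B$. In other words, there is an invertible
matrix $\sigma=(\sigma_{ab})$, with $\sigma_{ab}\in B_{d_a-d_b}$, such
that $\sigma(v)J'_t=\theta(v)$ for all $v$.

We replace $g_a$ by a homogeneous lifting of $\sum_b\sigma_{ab}y_b$.
Then $\theta$ becomes constant, that is, $f^*_i=\sum_lm_{il}p_l$ with
$m_{il}\in B$ homogeneous. The homogeneous element $\det(m_{il})$ has no
zeros on $V\setminus\{0\}$, so it is a non-zero constant. Lifting
$(m_{il})$ to $R$ and applying its inverse to the $f_i$, we get
$f_i^*=p_i$.

For the last assertion, fix $x\in Z$. Since $J$ is homogeneous and
generated in degree $t$, the ideal of initial forms of
$\cI_X\hat\cO_{\PP^N,x}$ along $Z$ is generated in degree $t$, hence by
the $f_i^*$. So the class of $f$ in the free $B$-module
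$B\otimes(S/J')_n$ vanishes after completion at $x$. As $B$ is a domain,
it is zero.
\end{proof}

\begin{theorem}\label{model}
Under the assumption $(*)$ there are a regular sequence of forms
$g_1,\dots,g_\kappa\in R$ and an ideal $J'\subset S$, obtained from $J$
by a linear change of variables and homogeneous for the weights
$\deg y_a=\deg g_a$, such that
$$I(X)=\big(p(g_1,\dots,g_\kappa):\ p\in J'\big).$$
Moreover $X$ is unobstructed, and all points of $\Hi(\PP^N)$ near $X$
are obtained by varying the forms $g_a$.
\end{theorem}

\begin{proof}
We start from Lemma \ref{initial} and write $f_i=p_i(g)+u_i$. Suppose
that $u_i\in\fb^{t+n}$ for all $i$ and some $n\ge1$. We will modify the
$f_i$ and the $g_a$, keeping their degrees and initial forms, so that
this holds for $n+1$.

Let $u_i^*\in B\otimes S_{t+n}$ be the class of $u_i$. Let
$\sum s_ip_i=0$ be a syzygy with $s_i\in S_l$, homogeneous for the
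weight. Then
$$\sum s_i(g)u_i=\sum s_i(g)f_i\in I\cap\fb^{t+n+l},$$
so $\sum s_iu_i^*\in B\otimes J'$ by Lemma \ref{initial}. Therefore
$p_i\mapsto u_i^*$ defines an element of $B\otimes\Hom_S(J',S/J')$. By
rigidity we can write
$$u_i^*=\sum_av_a^*\,\frac{\partial p_i}{\partial y_a}
+\sum_lw_{il}^*\,p_l,\qquad
v_a^*\in B\otimes S_{n+1},\quad w_{il}^*\in B\otimes S_n .$$
Taking homogeneous components, we may assume that $v_a^*$ has weight
$d_a$ and that $w^*_{il}$ has weight $\deg f_i-\deg f_l$. We lift them
to forms $v_a\in\fb^{n+1}$ and $w_{il}\in\fb^n$. In Taylor's formula for
$p_i(g+v)$, the terms of order $\ge2$ lie in $\fb^{t+2n}$. Hence
$$f_i-\sum_lw_{il}f_l\equiv p_i(g+v)\pmod{\fb^{t+n+1}}.$$
By Nakayama's lemma, the forms $g_a+v_a$ generate $\fb$ and the forms
$f_i-\sum_lw_{il}f_l$ generate $I$. This is the required modification.
Once $t+n$ exceeds all the degrees $\deg f_i$ we have $u_i=0$, and the
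first assertion is proved.

The homomorphism $S\to R$, $y_a\mapsto g_a$, is flat. Hence
$\depth R/I\ge N+1-\kappa\ge2$, and the tangent space of the Hilbert
scheme at $X$ is
$$\Hom_R(I,R/I)_0=\big(R\otimes_S\Hom_S(J',S/J')\big)_0 .$$
By rigidity it consists of the maps
$p(g)\mapsto\sum_av_a(\partial p/\partial y_a)(g)$ with
$v_a\in R_{d_a}$. Let $U\subset\bigoplus_aR_{d_a}$ be the open set of
regular sequences. Substituting its points in $J'$ gives ideals with
constant Hilbert function, hence a morphism $U\to\Hi(\PP^N)$. We have
just seen that its tangent map at $g$ is surjective. Since $U$ is
smooth, it follows that $\Hi(\PP^N)$ is smooth at $X$ and that the
morphism is smooth at $g$. So its image contains a neighbourhood of $X$.
\end{proof}

The last paragraph of the proof is the standard argument for flat
pull-backs of rigid algebras (cf. \cite{El}, \cite{He}). What is new is
that $X$ is such a pull-back.

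\vskip 2mm
Following \cite{KM}, we call a subscheme of codimension $c$ {\em
standard determinantal} if the maximal minors of a homogeneous
$t\times(t+c-1)$ matrix generate its saturated ideal. We write
$W_s(\underline b;\underline a)\subset\Hi(\PP^N)$ for the irreducible
locus of those whose matrix has entries of degrees $a_j-b_i$. We say
that $X$ has {\em generic determinantal singularities of size $t$} if,
for every $x\in X$, the ideal $\cI_{X,x}$ is generated by the maximal
minors of a $t_x\times(t_x+c-1)$ matrix whose entries are part of a
regular system of parameters, and $t=\max_xt_x$. By Bertini's theorem,
the general member of $W_s(\underline b;\underline a)$ has this property
when all $a_j-b_i$ are positive and $N\ge t(t+c-1)$. We obtain the
following converse.

\begin{corollary}\label{det}
Let $X\subset\PP^N$ be a subscheme of codimension $c\ge2$ with generic
determinantal singularities of size $t$. Put
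$$r=\sum_{i=0}^{c-1}\binom{t+c-1}{t+i}\binom{t+i-1}{i},\qquad
z=t(t+c-1),$$
and assume $N\ge(r-1)q(r)$. The following are equivalent:
\begin{itemize}
\item[(i)] $X$ is standard determinantal;
\item[(ii)] $X$ is ACM;
\item[(iii)] $H^i_*(\cI_X)=0$ for $r+z-1$ consecutive values of $i$
between $1$ and $N-1$.
\end{itemize}
If they hold, then $X$ is defined by a homogeneous $t\times(t+c-1)$
matrix whose entries form a regular sequence, $\Hi(\PP^N)$ is smooth at
$X$, and its component through $X$ is the closure of the corresponding
locus $W_s(\underline b;\underline a)$.
\end{corollary}

\begin{proof}
By the Eagon--Northcott resolution \cite{EN}, $r$ is the total Betti
number of the ideal $J$ of maximal minors of a generic $t\times(t+c-1)$
matrix. It increases strictly with $t$. Hence $r(\cI_X)=r$,
$Z(\cI_X)=\{x:t_x=t\}$ and $z(\cI_X)=z$. The same resolution gives (i)
$\Rightarrow$ (ii). Since $N\ge2q(r)>2(r+z)$ and $c\le z$, we have
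$\dim X\ge r+z-1$, so (ii) $\Rightarrow$ (iii).

Assume (iii). By Example \ref{minors}, Theorem \ref{model} applies. It
remains to see that $J'$ is the ideal of maximal minors of a matrix of
independent linear forms which is homogeneous for the weights. This is
clear for $t=1$. For $t\ge2$ the stabilizer of $J'$ preserves the cone
of matrices of rank $\le1$, which is obtained from $V(J')$ by taking
singular loci repeatedly. So its identity component is the image of
$\GL_t\times\GL_{t+c-1}$. The torus $\{\delta_\tau\}$ lies in this group
and is conjugate there to a diagonal torus. Hence, after row and column
operations, the entries of the matrix are homogeneous, with weights of
the form $a_j-b_i$. Substituting the $g_a$ proves (i). The other
assertions follow from Theorem \ref{model}.
\end{proof}

\begin{remark}
The dimension of the component in Corollary \ref{det} is the one
predicted in \cite{KM}; see \cite{Kl}. By Example \ref{minors}, Theorem
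\ref{model} applies in the same way to minors of any size.
\end{remark}

\section{Conjecture}

The inequality $N\ge(r-1)q(r)$ enters the proof of Theorem \ref{MAIN}
only through Proposition \ref{ranks}. We expect that it is superfluous.

\begin{conjecture}\label{conj}
Let $M$ be a finitely generated graded $R$-module with
$\depth M>r(\tilde M)+z(\tilde M)$. Then
$\beta_i(M)=\beta_i(\tilde M,x)$ for all $i$ and all $x\in Z(\tilde M)$.
\end{conjecture}

By Example \ref{sharp}, the bound would be optimal. The conjecture holds
when $\tilde M$ is a vector bundle, by \cite{EG}. It holds when no
degree is repeated in the minimal free resolution, by Corollary
\ref{pdgap}. For each value of $r$, Theorem \ref{MAIN} proves it for all
but finitely many $N$.

\begin{thebibliography}{99}

\bibitem{ABW} K. Akin, D.A. Buchsbaum and J. Weyman, {\em Schur functors
and Schur complexes}, Adv. Math. {\bf 44} (1982), 207--278.

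\bibitem{AL} B. Ang\'eniol and M. Lejeune-Jalabert, {\em Calcul
diff\'erentiel et classes caract\'eristiques en g\'eom\'etrie
alg\'ebrique}, Hermann, Paris, 1989.

\bibitem{At} M.F. Atiyah, {\em Complex analytic connections in fibre
bundles}, Trans. Amer. Math. Soc. {\bf 85} (1957), 181--207.

\bibitem{ABI} L.L. Avramov, R.-O. Buchweitz and S. Iyengar, {\em Class
and rank of differential modules}, Invent. Math. {\bf 169} (2007),
1--35.

\bibitem{BR} A. Berele and A. Regev, {\em Hook Young diagrams with
applications to combinatorics and to representations of Lie
superalgebras}, Adv. Math. {\bf 64} (1987), 118--175.

\bibitem{BV} W. Bruns and U. Vetter, {\em Determinantal rings}, Lecture
Notes in Math. {\bf 1327}, Springer, 1988.

\bibitem{De} P. Deligne, {\em Cat\'egories tensorielles}, Mosc. Math. J.
{\bf 2} (2002), 227--248.

\bibitem{EN} J.A. Eagon and D.G. Northcott, {\em Ideals defined by
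matrices and a certain complex associated with them}, Proc. Roy. Soc.
London Ser. A {\bf 269} (1962), 188--204.

\bibitem{Ein} L. Ein, {\em An analogue of Max Noether's theorem}, Duke
Math. J. {\bf 52} (1985), 689--706.

\bibitem{EHU} D. Eisenbud, C. Huneke and B. Ulrich, {\em Heights of
ideals of minors}, Amer. J. Math. {\bf 126} (2004), 417--438.

\bibitem{El} G. Ellingsrud, {\em Sur le sch\'ema de Hilbert des
vari\'et\'es de codimension 2 dans $\PP^e$ \`a c\^one de
Cohen--Macaulay}, Ann. Sci. \'Ecole Norm. Sup. {\bf 8} (1975), 423--431.

\bibitem{ESS} D. Erman, S.V Sam and A. Snowden, {\em Strength and
Hartshorne's Conjecture in high degree}, arXiv:1804.09730.

\bibitem{EG} E.G. Evans and P. Griffith, {\em The syzygy problem}, Ann.
of Math. {\bf 114} (1981), 323--333.

\bibitem{FF} D. Faenzi and M.L. Fania, {\em On the Hilbert scheme of
varieties defined by maximal minors}, Math. Res. Lett. {\bf 21} (2014),
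297--311.

\bibitem{Fa} G. Faltings, {\em Ein Kriterium f\"ur vollst\"andige
Durchschnitte}, Invent. Math. {\bf 62} (1981), 393--401.

\bibitem{Fe} T. Fedorov, {\em On projective varieties of degree less
than their dimension}, arXiv:2612.15357.

\bibitem{Ha} R. Hartshorne, {\em Varieties of small codimension in
projective space}, Bull. Amer. Math. Soc. {\bf 80} (1974), 1017--1032.

\bibitem{He} J. Herzog, {\em Deformationen von Cohen--Macaulay
Algebren}, J. Reine Angew. Math. {\bf 318} (1980), 83--105.

\bibitem{Kl} J.O. Kleppe, {\em Deformations of modules of maximal grade
and the Hilbert scheme at determinantal schemes}, J. Algebra {\bf 407}
(2014), 246--276.

\bibitem{KM} J.O. Kleppe and R.M. Mir\'o-Roig, {\em Dimension of
families of determinantal schemes}, Trans. Amer. Math. Soc. {\bf 357}
(2005), 2871--2907.

\bibitem{KM2} J.O. Kleppe and R.M. Mir\'o-Roig, {\em Deformation and
unobstructedness of determinantal schemes}, Mem. Amer. Math. Soc.
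{\bf 286} (2023).

\bibitem{Le} K. Lebelt, {\em Freie Aufl\"osungen \"au\ss erer Potenzen},
Manuscripta Math. {\bf 21} (1977), 341--355.

\bibitem{KPR} N. Mohan Kumar, C. Peterson and A.P. Rao, {\em Monads on
projective spaces}, Manuscripta Math. {\bf 112} (2003), 183--189.

\bibitem{PS} C. Peskine and L. Szpiro, {\em Syzygies et
multiplicit\'es}, C. R. Acad. Sci. Paris S\'er. A {\bf 278} (1974),
1421--1424.

\bibitem{Se} J.-P. Serre, {\em Faisceaux alg\'ebriques coh\'erents},
Ann. of Math. {\bf 61} (1955), 197--278.

\end{thebibliography}

\end{document}
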